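\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\C{{\mathbb{C}}}
\newcommand\D{{\mathbb{D}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\eps{{\varepsilon}}
\newcommand\tr{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The local circular law from few bits]{Pseudorandom matrices: \\ The local circular law from polylogarithmically many bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{60B20, 68Q87}

\begin{abstract}
We construct an explicit $n \times n$ sign matrix $M_n$ from $\log^{O(1)} n$ random bits with the following property. For every complex matrix $A$ of polynomial norm, $\log|\det(A+M_n)|$ lies within $\log^{O(1)} n$ of an explicit deterministic quantity with overwhelming probability.

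It follows that $\frac{1}{\sqrt n} M_n$ obeys the circular law down to the scale $n^{-1/2} \log^{O(1)} n$, in the bulk and at the edge. This scale is optimal up to the power of the logarithm. The corresponding local law holds for every deterministic deformation of polynomial norm, with no regularity assumption.

The proof inserts the rows in polylogarithmically many batches, and follows a variational formula for the determinant through this process.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the amount of randomness needed for the circular law. We show that a sign matrix generated from polylogarithmically many random bits can obey this law on essentially the same scales as a matrix of $n^2$ independent signs. We begin by describing the ensemble.

\begin{definition}[Pseudorandom matrices]\label{def:model}
Fix a complex random variable $\xi$, the \emph{atom distribution}, with $\E \xi = 0$, $\E|\xi|^2 = 1$, and
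\begin{equation}\label{moments}
\E |\xi|^r \leq (C_0 r)^r
\end{equation}
for some constant $C_0 \geq 1$ and all $r \geq 1$. A \emph{$k$-wise independent array} is an array in which any $k$ or fewer entries are independent copies of $\xi$. Let $n$ be large, let $L$ be the least power of two with $L \geq \log^2 n$, and put
$$ p := L^{-30}, \qquad J := L^{31}, \qquad K := L^{50}, \qquad m := L^{200000}. $$

A \emph{layered matrix} $X$, with at most $n$ rows and at most $n$ columns, is built from the following jointly independent objects. First, there are $L^2$-wise independent arrays $X_1,\ldots,X_{J+1}$ of the same shape as $X$. Second, there are vectors $\chi_1,\ldots,\chi_J$ indexed by the rows, each having $L$-wise independent entries in $\{0,1\}$ of mean $p$. Row $i$ of $X$ is row $i$ of $X_\ell$, where $\ell$ is the least index with $\chi_\ell(i)=1$, or $\ell = J+1$ if there is no such index.

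An $n \times n$ \emph{pseudorandom matrix} is a matrix of the form
$$ M_n = \begin{pmatrix} X & B \\ B' & D \end{pmatrix}. $$
Here $X$ is an $(n-m) \times (n-m)$ layered matrix, each column of $B$ and each row of $B'$ is a $4$-wise independent array, and each entry of $D$ is a copy of $\xi$. We require $X$, the $m$ columns of $B$, the $m$ rows of $B'$ and the $m^2$ entries of $D$ to be jointly independent.
\end{definition}

There are two examples to keep in mind.
\begin{itemize}
\item An \emph{iid matrix}, whose entries are independent copies of $\xi$, is a pseudorandom matrix.
\item In the \emph{explicit sign ensemble}, $\xi$ is a uniform sign. We obtain each $k$-wise independent family above by evaluating a uniformly random polynomial of degree less than $k$ at distinct points of a field with $2^w$ elements, where $w = \lceil 2 \log_2 n \rceil$ (see \cite{joffe}). A sign is read from one bit of the value, and $\chi_\ell(i)$ records whether the first $\log_2(1/p)$ bits vanish. This uses
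$$ O( (JL^2 + m) \log n + m^2 ) = \log^{O(1)} n $$
random bits. Any given entry of $M_n$ can be computed from them in time $\log^{O(1)} n$.
\end{itemize}

We write $X = O(Y)$ or $X \ll Y$ if $|X| \leq CY$ with $C$ independent of $n$. An event holds with \emph{overwhelming probability} if it fails with probability $O(n^{-b})$ for every fixed $b$. A failure probability of $n^{O(1)} e^{-cL}$ with $c>0$ fixed is of this type. We denote the operator and Frobenius norms by $\|\cdot\|$ and $\|\cdot\|_F$, singular values by $\sigma_1 \geq \sigma_2 \geq \cdots$, eigenvalues by $\lambda_i$, the unit disk by $\D$, and area measure by $d^2 z$.

The global behaviour of the spectrum of an iid matrix is described by the following theorem.

\begin{theorem}[Circular law]\label{circ}
If $M_n$ is an iid matrix, then the empirical distribution of the eigenvalues of $\frac{1}{\sqrt n} M_n$ converges almost surely to the uniform measure on $\D$.
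\end{theorem}

See \cite{TVcirc} for a proof, which does not need \eqref{moments}, and \cite{BC} for the history. The typical distance between neighbouring eigenvalues is of order $n^{-1/2}$. Bourgade, Yau and Yin, and then Yin, showed that the law persists almost down to that scale.

\begin{theorem}[Local circular law]\label{byy}
Let $M_n$ be a real iid matrix. Fix $z_0 \in \C$, $0 < a \leq 1/2$, $\eps>0$ and $f \in C_c^\infty(\C)$. Then with overwhelming probability, the eigenvalues $\lambda_i$ of $\frac{1}{\sqrt n} M_n$ satisfy
$$ \sum_{i=1}^n f(n^a(\lambda_i - z_0)) = \frac{n}{\pi} \int_\D f(n^a(z-z_0))\, d^2 z + O(n^\eps). $$
\end{theorem}

\begin{proof} See \cite{BYY1, BYY2, Yin}. \end{proof}

Tao and Vu \cite{TVnon} proved a related local law under a moment matching hypothesis, by showing that the log-determinant is concentrated. G\"otze, Naumov and Tikhomirov \cite{GNT} obtained logarithmic errors away from the edge.

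How much of the randomness in these theorems is necessary? For Hermitian matrices, the global version of this question is answered by the moment method. Bounded independence already gives the semicircle law, and Soloveychik, Xiang and Tarokh \cite{SXT} used this to produce sign matrices obeying that law from very few bits; see also \cite{CX}. Moments do not control the spectrum of a non-Hermitian matrix. Following Girko \cite{girko}, one has instead to estimate the log-determinants of its shifts, and a single very small singular value can ruin these.

The circular law has been extended to many dependent or sparse ensembles; see for instance \cite{ACW, AK, RT}. These ensembles still use at least a linear number of random bits. The related problem of derandomizing the regularization of a matrix by noise has been raised in numerical linear algebra \cite{simons}. Shah, Srivastava and Zeng \cite{SSZ} use $n \log^{O(1)} n$ bits for this. Chenakkod, Derezi\'nski, Dong and Rudelson \cite{CDDR} obtain a least singular value bound of the optimal order from $O(n \log n)$ bits. As far as we know, it has remained open whether an explicit ensemble of sign matrices using $o(n)$ random bits can satisfy the conclusion of Theorem \ref{byy}.

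We show that polylogarithmically many bits are enough. For a complex matrix $A$, not necessarily square, define
\begin{equation}\label{psi}
\Psi(A) := \max_{t \geq 0} \big( \log \det(AA^* + t) - t \big).
\end{equation}

\begin{theorem}[Main theorem]\label{main}
There is an absolute constant $C_1$ with the following property. Let $M_n$ be a pseudorandom matrix, fix $C>0$, and let $A$ be a deterministic complex $n \times n$ matrix with $\|A\| \leq n^C$. Then with overwhelming probability, uniformly in $A$, one has
$$ \Big| \log |\det(A+M_n)|^2 - \Psi(A) \Big| \leq \log^{C_1} n $$
and $\sigma_n(A+M_n) \geq \exp(-\log^{C_1} n)$.
\end{theorem}

\begin{remark}\label{annealed}
For an iid matrix, expanding the determinant into minors gives
$$ \E |\det(A+M_n)|^2 = \int_0^\infty e^{-t} \det(AA^*+t)\, dt = e^{\Psi(A) + O(\log n)}. $$
Thus the theorem says that the determinant is within a quasipolynomial factor of its root mean square in the iid model. See \cite{HS} for a recent second moment approach to limiting spectral measures of matrices with independent entries.
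\end{remark}

\begin{remark}
Any sign ensemble satisfying the conclusion of Theorem \ref{main} needs more than $\log_2 n$ random bits. Indeed, suppose that $M_n$ takes only the values $M^{(1)},\ldots,M^{(n)}$, and let column $i$ of $A$ be column $i$ of $-M^{(i)}$. Then $A+M_n$ is always singular. So the number of bits is optimal up to the power of the logarithm. We have not tried to make our exponents small.
\end{remark}

To pass from determinants to eigenvalues, we introduce the rescaled potential
$$ u_A(z) := \frac12 \max_{s \geq 0} \Big( \frac1n \log \det\big( (A-z)(A-z)^* + s \big) - s \Big). $$
The distribution $\frac{1}{2\pi} \Delta u_A$ is the Brown measure of the sum of $A$ and a free circular element (see \cite{zhong}), although we will not use this fact.

\begin{corollary}[Local law for all deformations]\label{deformed}
Let $M_n$, $A$, $C$ be as in Theorem \ref{main}, fix $b>0$, and let $\lambda_i$ be the eigenvalues of $A + \frac{1}{\sqrt n} M_n$. With overwhelming probability, every $C^2$ function $f$ supported in $\{|z| \leq n^C\}$ satisfies
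$$ \Big| \sum_{i=1}^n f(\lambda_i) - \frac{n}{2\pi} \int_\C u_A \, \Delta f \, d^2 z \Big| \leq \|\Delta f\|_{L^1} \log^{C_1} n + n^{-b} \|\Delta f\|_{L^\infty}. $$
\end{corollary}

\begin{proof}
Let $h(z) := \sum_i \log|\lambda_i - z| - n u_A(z)$. By Green's formula, the quantity to be bounded is $\frac{1}{2\pi} |\int h \, \Delta f \, d^2 z|$. Let $\Omega$ be the set of $z$ with $|z| \leq n^C$ and $|h(z)| > \log^{C_1} n$. We have
$$ \Psi(\sqrt n (A-z)) = n \log n + 2n u_A(z). $$
Theorem \ref{main} (with a larger $C$) and Fubini's theorem therefore show that the expected area of $\Omega$ is $O(n^{-b'})$ for every fixed $b'$. By Markov's inequality, for each fixed $b'$ the area is at most $n^{-b'}$ with overwhelming probability.

By \eqref{moments}, with overwhelming probability all entries of $M_n$ have modulus at most $n$, and then $|\lambda_i| \leq n^{O(1)}$. Also $u_A(z) = O(\log n)$ for $|z| \leq n^C$. So the $L^2$ norm of $h$ on this disk is $n^{O(1)}$. If $b'$ is large enough, Cauchy--Schwarz gives $\int_\Omega |h| \, d^2 z \leq n^{-b}$, and the claim follows.
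\end{proof}

No assumption is made here on the location of $f$ relative to the spectrum, or on the normality or pseudospectrum of $A$. We do not know of an earlier result in this generality even for iid matrices. For $A=0$ we obtain the promised version of Theorem \ref{byy}.

\begin{corollary}[Local circular law from few bits]\label{lcl}
The conclusions of Theorems \ref{circ} and \ref{byy} hold for every pseudorandom matrix, and in particular for the explicit sign ensemble. The error $O(n^\eps)$ may be replaced by $O(\log^{C_1} n)$. Moreover, with overwhelming probability, every disk $\mathcal{B} \subset \{|z| \leq 10\}$ satisfies
$$ \#\{ i : \lambda_i \in \mathcal{B} \} = \frac{n}{\pi} \operatorname{area}(\mathcal{B} \cap \D) + O\big( (1 + r \sqrt n) \log^{C_1} n \big), $$
where $r$ is the radius of $\mathcal{B}$ and the $\lambda_i$ are the eigenvalues of $\frac{1}{\sqrt n} M_n$.
\end{corollary}

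\begin{proof}
The function $u_0$ equals $\frac12(|z|^2-1)$ on $\D$ and $\log|z|$ elsewhere, so $\frac{1}{2\pi} \Delta u_0 = \frac1\pi 1_\D$. Since $\|\Delta f\|_{L^1}$ is invariant under dilations, Corollary \ref{deformed} gives the local law. Together with the Borel--Cantelli lemma it also gives the global law. For the last claim, bound $1_{\mathcal B}$ above and below by smooth functions with values in $[0,1]$ which agree with it outside the $n^{-1/2}$-neighbourhood of $\partial \mathcal{B}$ and have Laplacian $O(n)$. This neighbourhood has area $O((1+r\sqrt n)/n)$.
\end{proof}

Our results count eigenvalues to polylogarithmic accuracy. They do not identify the microscopic correlation functions of the explicit sign ensemble.

Theorem \ref{main} is proved in Sections \ref{rect-sec}--\ref{moment-sec}. The border $B, B', D$ serves only to pass from slightly rectangular matrices to square ones. For a rectangular layered matrix, we reveal the rows one layer at a time. To each intermediate stage we attach a potential, modelled on Remark \ref{annealed}, which predicts the final log-determinant on the assumption that the unrevealed rows will be iid. Replacing a layer of these hypothetical rows by actual ones changes the potential very little. The reason is that the change is controlled by polynomials of degree at most $L$ in the new entries, whose $L$-th moments are the same as for independent entries. No delocalization estimate is needed, which is why $A$ can be arbitrary.

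Several of the techniques are borrowed. Filling in variables through repeated pseudorandom restrictions goes back to Ajtai and Wigderson \cite{AW}, and Meka and Zuckerman \cite{MZ} used Lindeberg replacement on blocks of bounded independence. Tao and Vu \cite{TVsharp} controlled a replacement argument through high moments in order to obtain polylogarithmic errors with overwhelming probability. The way in which we move the parameter $t$ is a discrete form of the method of characteristics (see e.g. \cite{HL}). The cancellation in Section \ref{moment-sec} is a form of the non-backtracking expansion (see e.g. \cite{FS}). The only substantial result that we use without proof is a theorem of Jain \cite{jain}, which we apply to a matrix of polylogarithmic size.

\section{Reduction to rectangular matrices}\label{rect-sec}

We first check that $\Psi$ is insensitive to small changes of shape.

\begin{lemma}\label{psilem}
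Let $A$ have at most $n$ rows and at most $n$ columns, and suppose that $\|A\| \leq e^L$. Then deleting a row or a column of $A$ changes $\Psi(A)$ by $O(L)$. Also, for $1 \leq \kappa \leq n$,
$$ \max_{t>0} \big( \log\det(AA^*+t) + \kappa \log t - t \big) = \Psi(A) + O(\kappa \log n). $$
\end{lemma}

\begin{proof}
Each function being maximized is decreasing for $t > 2n$, and drops by at most $1$ when $t$ is replaced by $t+1$. At a cost of $O(1)$ we may therefore restrict to $1 \leq t \leq 2n+1$. The second claim follows. In this range, deleting a column subtracts a positive semidefinite matrix of rank at most one from $AA^*$, and divides the determinant by a factor in $[1, 1+e^{2L}]$. Deleting a row divides the determinant by a Schur complement, which lies in $[t, t + e^{2L}]$.
\end{proof}

The bulk of the work is to prove the following analogue of Theorem \ref{main}.

\begin{proposition}[Rectangular case]\label{rect}
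Let $\kappa \in \{K,K+1\}$, let $X$ be an $N \times (N+\kappa)$ layered matrix, and let $A$ be a deterministic matrix of the same shape with $\|A\| \leq e^L$. Then with overwhelming probability, uniformly in $A$,
$$ \log \det\big( (A+X)(A+X)^* \big) = \Psi(A) + O(L^{81}). $$
\end{proposition}

We will also need a least singular value bound which tolerates very large shifts.

\begin{theorem}[{\cite[Theorem 1.1]{jain}}]\label{jain}
Let $\xi$ be a complex random variable of mean zero and variance one. Let $D$ be a $d \times d$ matrix of independent copies of $\xi$, and let $A$ be a deterministic complex $d \times d$ matrix with $\|A\| \leq 2^{d^{0.001}}$. If $\alpha \geq 2^{-d^{0.001}}$ and
$$ \eta \leq \big( C_\xi (\|A\| + \sqrt d) \alpha^{-1} d^2 \big)^{-300 \log(1/\alpha)/\log d}, $$
then $\P( \sigma_d(A+D) \leq \eta ) \leq C_\xi \alpha$. Here $C_\xi$ depends only on $\xi$.
\end{theorem}

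Postponing the proof of Proposition \ref{rect}, we deduce Theorem \ref{main}. Write $W := A+M_n$. Whenever we reveal entries of $M_n$ we may assume, by \eqref{moments}, that they have modulus at most $n$. Every revealed submatrix of $W$ then has norm at most $e^L$.

\emph{Step 1: the core has few small singular values.} Let $W_0$ be the top left $(n-m) \times (n-m)$ block of $W$. Let $Z$ consist of the first $N := n-m-K$ rows of $W_0$, and let $Z^{(i)}$ be $Z$ with row $i$ removed. A submatrix of a layered matrix is layered, so Proposition \ref{rect} applies to $Z$ and to each $Z^{(i)}$. Using Lemma \ref{psilem}, we find that with overwhelming probability
\begin{equation}\label{zdet}
\log\det(ZZ^*) = \Psi(A) + O(mL)
\end{equation}
and
$$ \sigma_N(Z)^{-2} \leq \tr (ZZ^*)^{-1} = \sum_{i=1}^N \frac{\det(Z^{(i)} Z^{(i)*})}{\det(ZZ^*)} \leq \exp(O(L^{81})). $$
In particular $\sigma_N(Z) \geq \exp(-L^{82})$, and so at most $K$ singular values of $W_0$ are less than $\exp(-L^{82})$. We condition on such a $W_0$.

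Put $\Lambda := e^{2KL}$. By the pigeonhole principle, there is $\delta = \exp(-L^{82}) \Lambda^{-5h}$, with $0 \leq h \leq K$, such that no singular value of $W_0$ lies in $[\Lambda^{-5}\delta, \delta)$. Let $r \leq K$ be the number of singular values below $\Lambda^{-5} \delta$. Let $U$ and $V$ be the $(n-m) \times r$ matrices of the corresponding left and right singular vectors.

\emph{Step 2: adding $r$ rows and $r$ columns gives an invertible matrix.} We reveal the $m$ columns $b$ of the top right block of $W$ in turn, and select $r$ of them. As long as fewer than $r$ have been selected, choose a unit vector $v \in \C^r$ orthogonal to the images under $U^*$ of the selected columns. Select the next column $b$ if $|v^* U^* b| \geq 1/2$.

Conditionally on the past, $v^* U^* b$ is a constant $a$ plus a linear form in a $4$-wise independent array, with a unit coefficient vector. Its second absolute moment is $1+|a|^2$ and its fourth is $O((1+|a|^2)^2)$. By the Paley--Zygmund inequality, each trial succeeds with conditional probability at least some constant $c>0$. Since $m \geq KL$, we obtain $r$ columns with probability at least $1 - K(1-c)^L$.

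Let $B_*$ be the matrix of the selected columns. Each column of $U^* B_*$ is at distance at least $1/2$ from the span of the earlier ones. Hence $|\det(U^* B_*)| \geq 2^{-r}$, and so
$$ \|(U^* B_*)^{-1}\| \leq 2^r e^{Lr} \leq \Lambda. $$
In the same way we select $r$ rows of the bottom left block of $W$, forming a matrix $B'_*$ with $\|(B'_* V)^{-1}\| \leq \Lambda$. Consider the submatrix
$$ W_1 = \begin{pmatrix} W_0 & B_* \\ B'_* & D_* \end{pmatrix} $$
of $W$ obtained by adjoining the selected rows and columns to $W_0$. (If $r=0$ then $W_1 = W_0$.)

Let $\widehat W_0$ be $W_0$ with its $r$ smallest singular values replaced by zero. Suppose that
$$ \widehat W_0 x + B_* y = f, \qquad B'_* x + D_* y = g, \qquad \|f\|, \|g\| \leq 1. $$
Applying $U^*$ to the first equation gives $\|y\| \leq \Lambda$. Write $x = x_1 + V x_2$ with $V^* x_1 = 0$. The first equation now gives $\|x_1\| \ll \Lambda^2/\delta$, and the second gives $\|x_2\| \ll \Lambda^4/\delta$. Thus, with $\widehat W_0$ in place of $W_0$, the least singular value of $W_1$ is $\gg \Lambda^{-4} \delta$. Since $\|W_0 - \widehat W_0\| \leq \Lambda^{-5} \delta$, we conclude that
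$$ \|W_1^{-1}\| \ll \Lambda^4/\delta \leq \exp(O(L^{101})). $$

\emph{Step 3: the remaining corner.} Let $D_1$ be the $(m-r) \times (m-r)$ submatrix of $D$ in the rows and columns that were not selected. The selection did not involve $D$. So, conditionally on all the other entries of $M_n$, the entries of $D_1$ are independent copies of $\xi$. The Schur complement of $W_1$ in $W$ has the form $A_1 + D_1$, where $A_1$ is determined by the conditioning and $\|A_1\| \leq \exp(L^{102})$.

Since $(m-r)^{0.001} \gg L^{200}$, we may apply Theorem \ref{jain} with $\alpha = 2^{-L}$. It gives $\|(A_1+D_1)^{-1}\| \leq \exp(O(L^{103}))$ with overwhelming probability. The block inversion formula then yields
$$ \sigma_n(W) \geq \exp(-L^{104}). $$

All singular values of $W$ and $Z$ now lie between $\exp(-L^{104})$ and $e^L$. The matrix $Z$ is obtained from $W$ by deleting $m+K$ rows and $m$ columns. Therefore
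$$ \sigma_i(W) \geq \sigma_i(Z) \geq \sigma_{i+2m+K}(W) $$
whenever the indices are in range. It follows that
$$ \log|\det W|^2 = \log\det(ZZ^*) + O(mL^{104}). $$
Together with \eqref{zdet}, this proves Theorem \ref{main}. The rest of the paper is devoted to Proposition \ref{rect}.

\section{The potential, and the replacement of rows}\label{potential-sec}

Let $N, \kappa$ be as in Proposition \ref{rect}. A \emph{state} is a pair $(Z,R)$, where $Z$ is an $N \times (N+\kappa)$ matrix, $R \subset \{1,\ldots,N\}$, and the rows of $Z$ outside $R$ are linearly independent. One should think of $R$ as the set of rows to which noise has yet to be added. Let $P_R$ be the coordinate projection onto $R$. Then $ZZ^* + tP_R$ is positive definite for $t>0$, and we define
$$ g_{Z,R}(t) := \log\det(ZZ^* + tP_R) + \kappa \log t - t, \qquad \Phi(Z,R) := \max_{t>0} g_{Z,R}(t). $$
The function $g_{Z,R}(t) - \kappa \log t$ is concave, and $g_{Z,R}$ tends to $-\infty$ at $0$ and at $\infty$. So the maximum is attained at a unique point. By Lemma \ref{psilem}, the values of the potential $\Phi$ at the two ends of our process will be
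\begin{equation}\label{ends}
\begin{split}
\Phi(A, \{1,\ldots,N\}) &= \Psi(A) + O(K \log n), \\
\Phi(Z,\emptyset) &= \log\det(ZZ^*) + O(K \log n).
\end{split}
\end{equation}

The effect of a single layer is described by the following perturbation result.

\begin{proposition}[Stability of the determinant]\label{stab}
Let
$$ G = \begin{pmatrix} G^{rr} & G^{rc} \\ G^{cr} & G^{cc} \end{pmatrix} $$
be a deterministic Hermitian matrix whose diagonal blocks have size at most $n$. Suppose that for some $t \geq 1$ one has
\begin{equation}\label{hyp}
\|G\| \leq 1, \qquad \|G^{cc}\|_F^2 \leq t, \qquad \|G^{rr}\|_F^2,\ \|G^{rc}\|_F^2 \leq L^{-28} t.
\end{equation}
Let $Y$ be an $L^2$-wise independent array of the same shape as $G^{rc}$, and set
$$ \Xi := \frac{1}{\sqrt t} \begin{pmatrix} 0 & Y \\ Y^* & 0 \end{pmatrix}, \qquad \Sigma := \frac1t \begin{pmatrix} \tr G^{cc} & 0 \\ 0 & \tr G^{rr} \end{pmatrix}, $$
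where scalars stand for multiples of the identity. Then with overwhelming probability, uniformly in $G$ and $t$, the matrix $1 + G(\Xi+\Sigma)$ is invertible,
\begin{equation}\label{stab1}
\log|\det(1 + G(\Xi+\Sigma))| = \tfrac12 \tr(G\Sigma) + O(1),
\end{equation}
and the matrix $\widetilde G := (1+G(\Xi+\Sigma))^{-1} G$ satisfies
\begin{equation}\label{stab2}
\tr \widetilde G^{cc} = \tr G^{cc} + O(L^{42}).
\end{equation}
\end{proposition}

We now derive Proposition \ref{rect} from this. Start from the state $(A,\{1,\ldots,N\})$. Given the state $(Z,R)$ before step $\ell$, where $1 \leq \ell \leq J$, put $I := \{ i \in R: \chi_\ell(i) = 1\}$. Let $Y$ consist of the rows of $X_\ell$ indexed by $I$. Form $\widetilde Z$ by adding $Y$ to the corresponding rows of $Z$, and put $\widetilde R := R \setminus I$. We claim that, conditionally on the earlier steps, with overwhelming probability $(\widetilde Z, \widetilde R)$ is a state and
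\begin{equation}\label{step}
\Phi(\widetilde Z, \widetilde R) = \Phi(Z,R) + O(K).
\end{equation}
A given row remains in $R$ after $J$ steps with probability $(1-p)^J \leq e^{-L}$. So the final pair is $(A+X,\emptyset)$ with overwhelming probability. As $JK = L^{81}$, Proposition \ref{rect} follows from \eqref{ends}, \eqref{step} and the union bound.

To prove the claim, fix $(Z,R)$. Let $t$ be the maximizer of $g := g_{Z,R}$, and put $\Gamma := (ZZ^*+tP_R)^{-1}$. The equation $g'(t)=0$ reads
\begin{equation}\label{saddle}
t = \kappa + t \tr(P_R \Gamma).
\end{equation}
In particular $t \geq K$ and $\sum_{i \in R} \Gamma_{ii} \leq 1$. The matrix
\begin{equation}\label{proj}
\Pi := \begin{pmatrix} \sqrt t P_R \\ Z^* \end{pmatrix} \Gamma \begin{pmatrix} \sqrt t P_R & Z \end{pmatrix} = \begin{pmatrix} t P_R \Gamma P_R & \sqrt t P_R \Gamma Z \\ \sqrt t Z^* \Gamma P_R & Z^* \Gamma Z \end{pmatrix}
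\end{equation}
is an orthogonal projection. Hence $\Gamma_{ii} \leq 1/t \leq 1/K$ for $i \in R$.

Let
$$ \tau := \sum_{i \in I} \Gamma_{ii} = \sum_{i \in R} \chi_\ell(i) \Gamma_{ii}. $$
Expand $\E \tau^L$ and sum over the $L$ indices one at a time. The values not taken by earlier indices contribute a factor of at most $p$, and the repeated values contribute at most $L/K$. So $\E \tau^L \leq (p + L/K)^L$. By Markov's inequality,
\begin{equation}\label{tau}
\tau \leq L^{-28}
\end{equation}
with probability at least $1 - 2^{-L}$. We condition on a set $I$ obeying \eqref{tau}, which we may assume to be non-empty. The array $Y$ is still $L^2$-wise independent.

Next we linearize. Put
$$ H := \begin{pmatrix} P_R & t^{-1/2} Z \\ t^{-1/2} Z^* & -1 \end{pmatrix}, \quad \text{so that} \quad H^{-1} = \begin{pmatrix} t\Gamma & \sqrt t \, \Gamma Z \\ \sqrt t Z^* \Gamma & Z^* \Gamma Z - 1 \end{pmatrix}. $$
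Let $G$ be the principal submatrix of $H^{-1}$ which keeps the indices $I$ from the first block and all the indices from the second. We verify \eqref{hyp}.

Adding the identity to the block $G^{cc}$ turns $G$ into a principal submatrix of $\Pi$. Hence $\|G\| \leq 1$ and $0 \leq -G^{cc} \leq 1$. By \eqref{saddle},
$$ -\tr G^{cc} = N + \kappa - \tr(\Gamma ZZ^*) = \kappa + t \tr(P_R \Gamma) = t, $$
and so $\|G^{cc}\|_F^2 \leq t$. Finally, $\Pi^2 = \Pi$ gives
$$ \|G^{rr}\|_F^2 + \|G^{rc}\|_F^2 \leq \tr G^{rr} = \tau t. $$
Thus Proposition \ref{stab} applies, with
$$ \Sigma = \begin{pmatrix} -1 & 0 \\ 0 & \tau \end{pmatrix}, \qquad \tfrac12 \tr(G\Sigma) = -\tau t. $$
We assume from now on that its conclusions hold.

Extend $\Xi$ and $\Sigma$ by zero to matrices of the size of $H$. Then
$$ \widetilde H := H + \Xi + \Sigma = \begin{pmatrix} P_{\widetilde R} & t^{-1/2} \widetilde Z \\ t^{-1/2} \widetilde Z^* & -(1-\tau) \end{pmatrix}. $$
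Put $\tilde t := (1-\tau) t$. Taking Schur complements, we have
\begin{align*}
|\det H| &= t^{-N} \det(ZZ^* + tP_R), \\
|\det \widetilde H| &= (1-\tau)^\kappa \, t^{-N} \det(\widetilde Z \widetilde Z^* + \tilde t P_{\widetilde R}).
\end{align*}
The ratio $|\det \widetilde H|/|\det H|$ equals $|\det(1+G(\Xi+\Sigma))|$, which is non-zero. So $(\widetilde Z,\widetilde R)$ is a state. Writing $\tilde g := g_{\widetilde Z,\widetilde R}$, we obtain from \eqref{stab1} that
\begin{equation}\label{value}
\tilde g(\tilde t) - g(t) = \log|\det(1+G(\Xi+\Sigma))| + \tau t = O(1).
\end{equation}

We still have to show that $\tilde t$ nearly maximizes $\tilde g$. By the resolvent identity, $\widetilde G$ is the principal submatrix of $\widetilde H^{-1}$ with the same indices as $G$. Setting $\widetilde \Gamma := (\widetilde Z \widetilde Z^* + \tilde t P_{\widetilde R})^{-1}$, we therefore have
$$ -(1-\tau) \widetilde G^{cc} = 1 - \widetilde Z^* \widetilde \Gamma \widetilde Z. $$
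The trace of the right-hand side is $\kappa + \tilde t \tr(P_{\widetilde R} \widetilde \Gamma) = \tilde t + \tilde t \, \tilde g'(\tilde t)$. By \eqref{stab2}, the trace of the left-hand side is $\tilde t + O(L^{42})$. Hence $|\tilde t \, \tilde g'(\tilde t)| \leq \kappa/2$. Since $\tilde g(s) - \kappa \log s$ is concave, it follows that for every $x>0$,
$$ \tilde g(x \tilde t) - \tilde g(\tilde t) \leq \kappa \Big( \frac{|x-1|}{2} + \log x - x + 1 \Big) \leq \kappa. $$
Combined with \eqref{value}, this gives \eqref{step}. Our remaining task is to prove Proposition \ref{stab}.

\section{Stability of the determinant}\label{stab-sec}

The matrices $G\Xi$ and $G\Sigma$ need not be small, and one has to use the cancellation between them. To this end we put $\Theta(s) := s\Xi + s^2 \Sigma$ and expand $(1+G\Theta(s))^{-1} G$ in powers of $s$. The coefficients are given by
\begin{equation}\label{rec}
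Q_{-1} := 0, \qquad Q_0 := G, \qquad Q_j := -G(\Xi Q_{j-1} + \Sigma Q_{j-2}) \quad (j \geq 1).
\end{equation}
For $j \geq 1$ define
$$ T_j := \begin{cases} \tr(Q_{j-1} \Xi) + 2 \tr(Q_{j-2} \Sigma), & j \neq 2, \\ \tr(Q_1 \Xi) + \tr(G\Sigma), & j = 2. \end{cases} $$

\begin{proposition}[High moments]\label{high}
Under the hypotheses of Proposition \ref{stab}, for $1 \leq j \leq L$ and every deterministic matrix $F$ with $\|F\| \leq 1$, one has
$$ (\E |T_j|^L)^{1/L} \leq 2^{-j}, \qquad (\E |\tr(FQ_j)|^L)^{1/L} \leq L^{42} 2^{-j}. $$
\end{proposition}

This is proved in the next section. To deduce Proposition \ref{stab}, apply it with $F$ equal to each matrix unit, and with $F$ equal to the projection onto the second block. By Markov's inequality and the union bound, with overwhelming probability we have
\begin{equation}\label{good}
|T_j| \ll 2^{-j}, \qquad |\tr Q_j^{cc}| \ll L^{42} 2^{-j}, \qquad \|Q_j\| \leq n^2 2^{-j}
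\end{equation}
for all $1 \leq j \leq L$. By \eqref{moments} and \eqref{hyp}, we may also assume that $\|\Xi\|, \|\Sigma\| \leq n^2$. The rest of the argument is deterministic.

Let $0 \leq s \leq 1$, and put $Q(s) := \sum_{j=0}^{L-1} s^j Q_j$. By \eqref{rec},
$$ (1+G\Theta(s)) Q(s) = G + \mathcal{E}(s), $$
where
$$ \mathcal{E}(s) := s^L G(\Xi Q_{L-1} + \Sigma Q_{L-2}) + s^{L+1} G \Sigma Q_{L-1} $$
has norm at most $n^{O(1)} 2^{-L}$. Consequently
$$ (1+G\Theta(s)) (1 - Q(s)\Theta(s)) = 1 - \mathcal{E}(s) \Theta(s). $$
Thus $1+G\Theta(s)$ is invertible, with an inverse of norm $n^{O(1)}$, and
\begin{equation}\label{approx}
\| (1+G\Theta(s))^{-1} G - Q(s) \| \leq n^{O(1)} 2^{-L}.
\end{equation}
Taking $s=1$ and using \eqref{good}, we obtain \eqref{stab2}.

For \eqref{stab1}, we differentiate the log-determinant in $s$ and use \eqref{approx}:
\begin{align*}
\log|\det(1+G\Theta(1))| &= \operatorname{Re} \int_0^1 \tr\big( Q(s) (\Xi + 2s\Sigma) \big)\, ds + O(n^{O(1)} 2^{-L}) \\
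&= \frac12 \tr(G\Sigma) + \operatorname{Re} \sum_{j=1}^L \frac{T_j}{j} + O(n^{O(1)} 2^{-L}).
\end{align*}
In the second line, the term $\frac{2}{L+1} \tr(Q_{L-1}\Sigma)$ has been absorbed in the error. The sum is $O(1)$ by \eqref{good}, which proves Proposition \ref{stab}.

\section{Estimation of high moments}\label{moment-sec}

We finally prove Proposition \ref{high}. We will use a standard consequence of the Cauchy--Schwarz inequality.

\begin{lemma}\label{graph}
Consider a finite multigraph, with loops allowed, in which every vertex meets at least two distinct edges. Attach a summation variable $x_v$ with finite range to each vertex $v$, and a matrix $B_e$ to each edge $e = (v,v')$. Then
$$ \sum_{x} \prod_{e=(v,v')} |B_e(x_v,x_{v'})| \leq \prod_e \|B_e\|_F. $$
\end{lemma}

\begin{proof}
For $r \geq 2$ functions one has $\sum_x \prod_{i=1}^r |f_i(x)| \leq \prod_{i=1}^r \|f_i\|_{\ell^2}$. Apply this to one vertex at a time. Each application replaces the function on every edge at that vertex by its $\ell^2$ norm in the variable of that vertex. At the end, an ordinary edge contributes its Frobenius norm, and a loop contributes the $\ell^2$ norm of its diagonal.
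\end{proof}

\emph{Step 1: expansion into words.} We treat $T_j$ and $\tr(FQ_j)$ together. Let $G_0 := G$ in the first case and $G_0 := GFG$ in the second. Consider the word
\begin{equation}\label{word}
\tr( G_0 \, \Xi \, G \, \Xi \cdots G \, \Xi ),
\end{equation}
in which $\Xi$ occurs at \emph{positions} $1,\ldots,j$. A \emph{link} is a pair of positions $\{l,l+1\}$ with $1 \leq l < j$. In the case of $T_j$ with $j \geq 3$, we also count $\{j,1\}$ as a link. To \emph{contract} a link is to replace the corresponding (cyclic) factor $\Xi G \Xi$ by $\Sigma$.

Up to an overall sign, each of $T_j$ and $\tr(FQ_j)$ equals
\begin{equation}\label{incl}
\sum_{\mu} (-1)^{|\mu|} \, \big( \text{the word \eqref{word} with the links in $\mu$ contracted} \big),
\end{equation}
where $\mu$ ranges over all families of disjoint links. For $\tr(FQ_j)$ this follows by iterating \eqref{rec}. For $T_j$ with $j \geq 3$, the term $\tr(Q_{j-1}\Xi)$ collects the families that avoid position $j$. The two copies of $\tr(Q_{j-2}\Sigma)$ collect those containing $\{j-1,j\}$ and $\{j,1\}$ respectively. The cases $j=1,2$ follow directly from the definition.

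Now write
$$ \Xi = t^{-1/2} \sum_{i,a} \big( Y_{ia} e_i e_a^* + \overline{Y_{ia}} e_a e_i^* \big), $$
where the \emph{row index} $i$ runs over the first block and the \emph{column index} $a$ over the second. Expanding \eqref{word} assigns to each position $l$ a pair $\omega_l = (i_l,a_l)$ and one of two \emph{orientations}, according to which of the two terms is chosen. The resulting summand is the product of $t^{-j/2}$, one entry of $G_0$, $j-1$ entries of $G$, and $j$ random variables.

By the definition of $\Sigma$, contracting a link $\{l,l'\}$ has the following effect on this expansion. The two random variables at $l$ and $l'$ are replaced by $1$ if $\omega_l = \omega_{l'}$ and the two orientations are opposite, and by $0$ otherwise.

\emph{Step 2: cancellation.} Multiply $L/2$ copies of \eqref{incl} by $L/2$ copies of its complex conjugate, and take expectations. There are $jL \leq L^2$ positions in all. So we may replace $Y$ by an array of fully independent copies of $\xi$ without changing the expectation.

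Fix the orientations. By the moment-cumulant formula, the expectation of the product of the remaining random variables is a sum over the partitions of the uncontracted positions. Each part $\beta$ contributes the indicator that $\omega$ is constant on $\beta$, multiplied by a joint cumulant $c(\beta)$ of $|\beta|$ variables equal to $\xi$ or $\bar \xi$. Singletons contribute zero.

Call a set of positions \emph{backtracking} if it is a link in one of the copies and its two orientations are opposite. Such a set has cumulant $\E|\xi|^2 = 1$, so it contributes exactly what a contracted link does. We may therefore regard the contracted links as further parts, and obtain a partition $\pi$ of all the positions. A given $\pi$ arises once for each subset $\mu$ of its backtracking parts, with sign $(-1)^{|\mu|}$. These signs cancel unless $\pi$ has no backtracking part. Hence the moment in question equals
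\begin{equation}\label{sum}
\sum_{o,\pi} \operatorname{val}(o,\pi) \prod_{\beta \in \pi} c(\beta).
\end{equation}
Here $o$ runs over the choices of orientations, and $\pi$ runs over the partitions with no singletons and no backtracking parts. The quantity $\operatorname{val}(o,\pi)$ is $t^{-jL/2}$ times the sum, over all $\omega$ that are constant on each part, of the product of the matrix entries.

The formula for cumulants in terms of moments, together with \eqref{moments}, gives $|c(\beta)| \leq r^r \E|\xi|^r \leq (C_0 r^2)^r$, where $r = |\beta| \leq L^2$. There are $2^{jL}$ choices of $o$ and at most $(L^2)^{jL}$ choices of $\pi$. So the absolute value of \eqref{sum} is at most
\begin{equation}\label{count}
(2 C_0 L^6)^{jL} \max_{o,\pi} |\operatorname{val}(o,\pi)|.
\end{equation}

\emph{Step 3: the bound for $T_j$.} Given $o$ and $\pi$, we form a multigraph. Each part $\beta$ gives a \emph{row vertex} and a \emph{column vertex}, which carry the two coordinates of the common value of $\omega$ on $\beta$. Each entry of $G$ or $G_0$ in the product gives an edge between its two indices. The edge carries the appropriate block of $G$ or $G_0$, or the conjugate of that block. We call the edge coming from $G_0$ the \emph{closing edge} of its copy.

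Each copy contributes $j$ edges, and exactly $j$ of their $2j$ ends are at row vertices. Put $\eps := L^{-7}$. By \eqref{hyp}, a block of $G$ on an edge with $h \in \{0,1,2\}$ ends at row vertices has Frobenius norm at most
\begin{equation}\label{edge}
\eps^h \sqrt t.
\end{equation}

Both vertices of a part $\beta$ have degree $|\beta| \geq 2$, with loops counted twice. So the hypothesis of Lemma \ref{graph} can fail only at an \emph{isolated loop}, that is, at a vertex of degree two carrying a loop. In that case $\beta$ consists of two cyclically consecutive positions of one copy. Their orientations are opposite, because the edge between them has both ends of the same type.

For $T_j$ such a part would be backtracking, so there are no isolated loops. Lemma \ref{graph} and \eqref{edge} now give $|\operatorname{val}(o,\pi)| \leq \eps^{jL}$. By \eqref{count},
$$ (\E|T_j|^L)^{1/L} \leq (2C_0/L)^j \leq 2^{-j}. $$

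\emph{Step 4: the bound for $\tr(FQ_j)$.} Here the same reasoning shows that only a closing edge can be an isolated loop. By \eqref{hyp} we have $\|G\|_F^2 \leq 4t$. So $G_0 = GFG$ has Frobenius norm at most $2\sqrt t$ and trace norm at most $4t$.

Consider one copy. Let $d \leq j/2$ be the largest non-negative integer such that each of
$$ \{1,j\},\ \{2,j-1\},\ \ldots,\ \{d,j+1-d\} $$
is a part of $\pi$ with opposite orientations. If $d=0$, the closing edge is not an isolated loop, and we leave this copy unchanged. If $d \geq 1$, then $2d < j$, since otherwise $\{d,d+1\}$ would be backtracking. In this case we first sum over the $2d$ vertices of these $d$ parts. They fall into three groups.
\begin{itemize}
\item The vertex carrying the closing edge gives the trace of a diagonal block of $G_0$. This has modulus at most $4t$.
\item For $1 \leq l < d$, the edge between positions $l$ and $l+1$ is parallel to the edge between positions $j-l$ and $j+1-l$. These two edges form a connected component, whose contribution is at most the product of their Frobenius norms.
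\item The last vertex joins the edge between positions $d$ and $d+1$ to the edge between positions $j-d$ and $j+1-d$. Summing over it merges them into one edge, which carries a product of two blocks of $G$. Since $\|G\| \leq 1$, this product has Frobenius norm at most $\sqrt t$.
\end{itemize}
The merged edge closes up the positions $d+1,\ldots,j-d$. By the maximality of $d$, it is not an isolated loop. The degrees of the remaining vertices have not changed.

After treating every copy in this way, we can apply Lemma \ref{graph} to the remaining graph. In a copy with $d \geq 1$, all but three of the original edges are estimated by \eqref{edge}, and those three have at most six ends at row vertices. Including its factor $t^{-j/2}$, such a copy contributes at most
$$ t^{-j/2} \cdot 4t \cdot \sqrt t \cdot t^{(j-3)/2} \eps^{j-6} = 4 \eps^{j-6}. $$
A copy with $d=0$ contributes at most
$$ t^{-j/2} \cdot 2\sqrt t \cdot t^{(j-1)/2} \eps^{j-2} \leq 4\eps^{j-6}. $$
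Therefore $|\operatorname{val}(o,\pi)| \leq (4 \eps^{j-6})^L$, and \eqref{count} gives
$$ (\E|\tr(FQ_j)|^L)^{1/L} \leq 4 L^{42} (2C_0/L)^j \leq L^{42} 2^{-j} $$
for large $n$. This proves Proposition \ref{high}, and with it Theorem \ref{main}.

\end{document}
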